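\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{proc}{Procedure}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{An Optimal Fixed-Parameter Approximation Algorithm for the Hard Uniform Capacitated $k$-median Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hard uniform capacitated $k$-median problem asks for at most $k$ centers among a set of locations, each serving at most $M$ units of demand, so that the total service cost is as small as possible. We determine exactly how well it can be approximated in fixed-parameter time with parameter $k$. The answer is $1+\ln 2\approx 1.693$.

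We give a randomized $(1+\ln 2+\eps)$-approximation algorithm that violates no constraint, and we show that under Gap-ETH no smaller constant is possible. More generally, if the capacities may be increased by a factor $\beta\in[1,1.03]$, the optimal ratio is exactly $1+\beta\ln(2/\beta)$. It follows that in fixed-parameter time uniform capacities make $k$-median strictly harder. We also show that every ratio below $1+2/e\approx1.736$ is NP-hard, so no polynomial-time algorithm matches ours unless $\mathrm{P}=\mathrm{NP}$.
\end{abstract}

\section{Introduction}
An instance of the capacitated $k$-median problem (CKM) consists of a set $N$ of locations, a metric $c$ on $N$, a demand $d_j\ge0$ for each $j\in N$, a capacity $M$ and an integer $k$. All numbers are rational. A center can be opened at any location. The capacities are \emph{hard}, so a location hosts at most one center, and the demands are \emph{splittable}.

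Let $y_i$ indicate that location $i$ is a center, and let $x_{ij}$ be the part of the demand of $j$ that is sent to $i$. Then CKM is the following mixed integer program.
\begin{alignat*}{2}
\min\quad&\sum_{i,j\in N} d_j\,c(i,j)\,x_{ij}\\
\text{subject to:}\quad &\sum_{i\in N}x_{ij}=1,\quad\forall j\in N;\qquad&&\sum_{j\in N}d_jx_{ij}\le My_i,\quad\forall i\in N;\\
&\sum_{i\in N}y_i\le k;&&x_{ij}\ge0,\ y_i\in\{0,1\},\quad\forall i,j\in N.
\end{alignat*}
We assume that it is feasible and write $\OPT$ for its value. A solution has \emph{violation} $\beta$ if it satisfies these constraints with $\beta M$ in place of $M$. Its cost is still compared with $\OPT$. An algorithm runs in \emph{FPT time} if its running time is a function of $k$ times a polynomial in the input length.

\subsection{Related Work and Our Results}
Most work on CKM trades the approximation ratio against the violation. Charikar et al.~\cite{CGTS} obtained ratio $16$ with violation $3$. Byrka et al.~\cite{BFRS} brought the violation down to any constant above $2$, and Shanfei Li~\cite{SLi} improved the ratio to $6+10\alpha$ for violation $2+2/\alpha$, $\alpha\ge4$. Stronger relaxations later gave constant ratios with $(1+\eps)k$ centers~\cite{Li} or with violation $1+\eps$~\cite{BRU,DaiLi,DL}. Without any violation, tree embeddings give $O(\log k)$; see~\cite{ABMMW}. None of these trade-offs is known to be optimal.

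In FPT time, Adamczyk et al.~\cite{ABMMW} achieved ratio $7+\eps$ without violation, and Cohen-Addad and Li~\cite{CL} achieved $3+\eps$. Goyal, Jaiswal and Kumar~\cite{GJK} obtained $2+\eps$ for unit demands when every client is a possible center, as in our model. In this model the standard reduction from set cover~\cite{GK} gives a lower bound of only $1+1/e$, and it makes no use of the capacities.

More is known without capacities. In the \emph{supplier version}, where centers must come from a prescribed set, the optimal ratio is $1+2/e$ in FPT time~\cite{CGKLL} and, by a recent preprint~\cite{OAI}, in polynomial time. When every location is a possible center, Anand and Lee~\cite{AL} gave an FPT algorithm with ratio about $1.546$.

We prove matching upper and lower bounds for CKM. Let
\[
\tau(\beta)=1+\beta\ln\frac2\beta .
\]
\begin{itemize}
\item For every $\beta\in[1,1.03]$ we give a randomized FPT algorithm with ratio $\tau(\beta)+\eps$ and violation $\beta$ (Theorem~\ref{thm:main}). For $\beta=1$ the ratio is $1+\ln2+\eps$ and nothing is violated.
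\item For every $\beta\in[1,2]$, under Gap-ETH no FPT algorithm with violation $\beta$ has a constant ratio below $\tau(\beta)$, even for unit demands (Theorem~\ref{thm:lower}).
\item With general demands and no violation, every constant ratio below $1+2/e$ is NP-hard (Theorem~\ref{thm:poly}).
\end{itemize}
The table lists the FPT ratios, without the additive $\eps$.
\begin{center}
\begin{tabular}{c|c|c|c|c|c|c}
violation $\beta$ & 1 & 1.01 & 1.02 & 1.03 & 1.1 & 1.3\\\hline
previous algorithm \cite{GJK} & 2 & 2 & 2 & 2 & 2 & 2\\\hline
our algorithm & 1.6931 & 1.6900 & 1.6868 & 1.6835 & 1.6835 & 1.6835\\\hline
our lower bound & 1.6931 & 1.6900 & 1.6868 & 1.6835 & 1.6576 & 1.5600
\end{tabular}
\end{center}

Under these complexity assumptions there are three consequences. First, by comparison with~\cite{AL}, uniform capacities make $k$-median strictly harder in FPT time, even when they may be exceeded by $30\%$. Second, an arbitrarily small constant violation strictly improves the best ratio. Third, FPT algorithms are strictly stronger than polynomial-time algorithms for CKM. Anand and Lee~\cite{AL} point out that no such result was known for $k$-median or capacitated $k$-median.

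We do not determine the best polynomial-time ratio, and our bounds do not match for $\beta>1.03$. The number $1.03$ comes from the estimates in Lemma~\ref{lem:share}, which we have not optimized.

\subsection{The Main Idea Behind Our Algorithm}
An example explains the function $\tau$. Take a set system in which $k$ sets of size $M$ partition the universe. Sets and elements are the locations, and each element has unit demand. An element is at distance $1$ from the sets containing it, $2$ from other elements, and $3$ from the other sets. The optimum pays $1$ per element.

Suppose that we open $tk$ sets and $(1-t)k$ elements. In a hard instance, our sets miss an $e^{-t}$ fraction of the universe. The centers at elements can serve a $\beta(1-t)$ fraction of the universe at distance $2$, and the other missed elements pay $3$. For $\beta$ close to $1$, the best choice of $t$ therefore gives the average cost
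\[
\min_t\ \bigl(1+2e^{-t}-\beta(1-t)\bigr)=\tau(\beta),\qquad\text{attained at }t=\ln(2/\beta).
\]

We imitate this strategy in every instance. Following~\cite{CGKLL,CL}, for each optimal cluster we guess a nearby location, its \emph{leader}, and a set of \emph{candidates} that contains the optimal center. Following~\cite{AL}, some clusters open their leader and the others open a candidate. The difficulty is that a well-placed candidate takes demand away from other clusters. Independent rounding keeps the loads correct only in expectation, and their deviations may be as large as $M$.

We overcome this with two ideas. The first is to keep a fractional \emph{model} of the optimal solution, and to replace its parts one at a time by actual candidates while nearly preserving $\poly(k/\eps)$ statistics. These statistics control both the cost and the price of restoring the loads exactly. If no candidate preserves them, then in particular the optimal center does not. One of the statistics then distinguishes the model from the optimal solution. We guess which one and move the model closer to the optimum, which can happen only $\poly(k/\eps)$ times. This way of making progress comes from weak regularity and simulation lemmas~\cite{FK,TTV}.

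The second idea is a rule for sharing each demand among the clusters. It combines fair contention resolution~\cite{FV} with transfers from candidates to leaders. The transfers use up the extra capacity of the leaders, and they cancel in expectation.

\section{An Optimal Approximation Algorithm}
Fix a rational $\beta\in[1,1.03]$ and put $\lambda=\beta-1$. Let $\eps\le1/200$ be the reciprocal of an integer, and let $q$ be a rational with $\ln(2/\beta)\le q\le\ln(2/\beta)+\eps$. Then
\[
0.66\le q\le0.7\qquad\text{and}\qquad e^{-q}\le\beta/2 .
\]
The notation $O(\cdot)$ hides absolute constants. Sums over $j$ range over the locations with positive demand.

We assume $\OPT>0$. (If $\OPT=0$, each group of locations at mutual distance $0$ serves itself, and such a solution is easy to find.) By trying all smaller values of $k$, we may assume that an optimal solution has exactly $k$ centers $o_1,\dots,o_k$, all with positive load. From now on $i\in[k]$ indexes its clusters, and $x^*_{ij}$ is the fraction of $d_j$ served by $o_i$. For the analysis, define
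\[
L_i=\sum_jd_jx^*_{ij},\qquad C_i=\sum_jd_jx^*_{ij}\,c(j,o_i),\qquad\rho_i=\frac{C_i+\OPT/k}{L_i}.
\]
Note that $\sum_iL_i\rho_i=2\,\OPT$. The algorithm has four steps.

Step 1. We sample a small set of landmarks, and guess the leaders and the candidates.

Step 2. We define a convex set of models that contains the optimal solution.

Step 3. Given a model, we decide which clusters open their leader and how demand is shared.

Step 4. We either round the model to a set of centers, or move to a better model and return to Step 3.

\subsection{Step 1: Guessing Leaders and Candidates}
This step combines distance sampling, as in~\cite{GJK}, with color coding, as in~\cite{CL}. For a set $Z$ of \emph{landmarks}, let $z(u)$ be a fixed landmark nearest to $u$, and let $c(u,Z)=c(u,z(u))$. The \emph{type} of a location $u$ is the tuple $(z(u),(\theta_z)_{z\in Z})$, where $\theta_z$ is the least integer that is at least $-1/\eps$ and satisfies
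\[
c(u,z)\le c(z(u),z)+\eps\,\theta_z\,c(u,Z).
\]
By the triangle inequality $\theta_z\le1/\eps$, and the right-hand side is at most $c(u,z)+\eps\,c(u,Z)$.

\begin{proc}[Guess]\label{proc:guess}
Random choices are uniform unless stated otherwise.
\begin{enumerate}
\item Let $Z_0$ be a $7$-approximate solution of the uncapacitated instance~\cite{CGTS}. Set $Z:=Z_0$.
\item Perform $28k^3/\eps^2$ rounds. In each round, add the following locations of $N\setminus Z$ to $Z$, where they exist: the one nearest to $z$, for each $z\in Z_0$; and one sampled with probability proportional to $d_j\,c(j,Z_0)$.
\item Sort the locations $u$ of each type by $c(u,Z)$. Let $P$ consist of $Z$ and of the first $k$ and last $k$ locations of each type.
\item Choose a set $I\subseteq[k]$, leaders $\ell_1,\dots,\ell_k\in P$, and a color in $[k]$ for each location.
\item For each $i\in I$ do the following. Sample $j$ with probability proportional to $d_j\,c(j,Z)$, choose an integer $m\in[0,\log_2(36/\eps)]$, and put $\sigma=2^{-m}c(j,Z)$. Choose $z_i\in Z$, and an integer $n_z$ with $|n_z|\le16/\eps+1$ for each $z\in Z$. Let $F_i$ be the set of locations $u$ of color $i$ that are not leaders and satisfy $c(u,z)\le c(z_i,z)+\sigma n_z$ for all $z\in Z$.
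\end{enumerate}
The run is abandoned if two leaders coincide, or if some $F_i$ is undefined or empty.
\end{proc}

A cluster outside $I$ will always open its leader. We need such clusters because capacities are hard: if the demand of a cluster sits on a few occupied locations, there may be no free location close to its center.

\begin{lemma}\label{lem:guess}
With probability at least $2^{-\poly(k/\eps)}$, the following properties hold.

\textup{[\textbf{1a}]}. $|Z|=O(k^4/\eps^2)$ and $\sum_jd_j\,c(j,Z)\le7\,\OPT$.

\textup{[\textbf{1b}]}. The leaders are distinct. The sets $F_i$, $i\in I$, are disjoint and contain no leader, and $o_i\in F_i$.

\textup{[\textbf{1c}]}. For $i\notin I$, $\sum_jd_jx^*_{ij}\,c(j,\ell_i)\le(1+q)C_i+O(\eps)L_i\rho_i$.

\textup{[\textbf{1d}]}. For $i\in I$ there are numbers $0\le e_{ij}\le r_i\le8\rho_i$ such that, for all $j$ and all $u\in F_i$,
\[
c(j,\ell_i)\le c(j,o_i)+r_i,\qquad c(j,u)\le c(j,o_i)+2\min\{e_{ij},c(j,Z)\}+3\eps\rho_i,
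\]
and
\[
\sum_jd_jx^*_{ij}\bigl((1-q)r_i+(2q-1)e_{ij}\bigr)\le qC_i+9\eps L_i\rho_i .
\]
\end{lemma}
The proof is in Appendix~\ref{app:guess}. In the remaining steps we assume these properties.

\subsection{Step 2: Obtaining a Convex Set of Models}
Put $F_i=\{\ell_i\}$ for $i\notin I$, and define
\[
a_{ij}=c(j,\ell_i),\qquad b_{ij}=\max_{u\in F_i}c(j,u),\qquad R_j=c(j,Z)/\eps .
\]
\begin{definition}
A pair $(i,j)$ is \emph{near} if $\max\{a_{ij},b_{ij}\}<R_j$, and \emph{remote} otherwise. It is \emph{contested} if it is near and $i\in I$.
\end{definition}
\begin{definition}
A \emph{model} $v=(p,g)$ consists of numbers $p_{ij}\ge0$ with $\sum_ip_{ij}=1$ for all $j$ and $\sum_jd_jp_{ij}\le M$ for all $i$, and of a number $g_{ij}\in[0,p_{ij}]$ for each contested pair.
\end{definition}
The number $g_{ij}$ records how much a good candidate saves over the worst one. The \emph{true model} $v^*$ is given by $p_{ij}=x^*_{ij}$ and $g_{ij}=x^*_{ij}(b_{ij}-c(j,o_i))/R_j$.

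For $0\le w\le\lambda(1-q)$ let
\[
y(w)=1-\frac\beta2+\frac{\lambda(1-q)-w}{2}.
\]
The \emph{value} of a model is $\Phi(v)=\sum_{i,j}d_j\Phi_{ij}$, where
\[
\Phi_{ij}=\begin{cases}
\displaystyle\max_{0\le w\le\lambda(1-q)}\Bigl[p_{ij}\bigl((1-q+w)a_{ij}+(q-w)b_{ij}\bigr)-y(w)R_jg_{ij}\Bigr]&\text{if $(i,j)$ is contested,}\\[2mm]
p_{ij}\bigl((1-q)a_{ij}+qb_{ij}+2c(j,Z)\bigr)&\text{if $(i,j)$ is remote,}\\[1mm]
p_{ij}\,a_{ij}&\text{otherwise.}
\end{cases}
\]
The maximum is attained at an endpoint, so it is a maximum of two linear functions of $v$.

\begin{lemma}\label{lem:value}
$\Phi(v^*)\le(1+\beta q+O(\eps))\,\OPT$.
\end{lemma}
\begin{proof}
If $i\notin I$, then $a_{ij}=b_{ij}$, so $\Phi_{ij}\le(1+2\eps)x^*_{ij}a_{ij}$ for all $j$, and property \textbf{1c} applies.

Let $i\in I$ and write $c^*=c(j,o_i)$. If $(i,j)$ is contested, the bracket in the definition of $\Phi_{ij}$ equals
\[
x^*_{ij}\bigl[(1-q+w)a_{ij}+(q-w-y(w))b_{ij}+y(w)c^*\bigr].
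\]
Here $2(q-w-y(w))=2q-1+\lambda q-w\ge0$, so the three coefficients are nonnegative and sum to $1$. By property \textbf{1d}, the expression is at most
\[
x^*_{ij}\bigl[c^*+(1-q+w)r_i+(2q-1+\lambda q-w)e_{ij}+3\eps\rho_i\bigr].
\]
As $e_{ij}\le r_i$, this is largest at $w=\lambda(1-q)$. Hence
\begin{equation}\label{eq:pair}
\Phi_{ij}\le x^*_{ij}\Bigl[c^*+\beta\bigl((1-q)r_i+(2q-1)e_{ij}\bigr)+O(\eps)(c^*+\rho_i)\Bigr].
\end{equation}
If $(i,j)$ is remote, then $c(j,Z)\le\eps\max\{a_{ij},b_{ij}\}\le\eps(c^*+17\rho_i)$. Property \textbf{1d} gives $\Phi_{ij}\le x^*_{ij}[c^*+(1-q)r_i+4c(j,Z)+3\eps\rho_i]$, so \eqref{eq:pair} holds again.

By the last inequality of \textbf{1d}, we get $\sum_jd_j\Phi_{ij}\le(1+\beta q)C_i+O(\eps)L_i\rho_i$ for every $i$. Now sum over $i$.
\end{proof}

We try all powers of $1+\eps$ in a range of polynomial length. So we may assume that we know a number $\Gamma$ with
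\[
\max\{\OPT,\Phi(v^*)\}\le\Gamma\le(1+\beta q+O(\eps))\,\OPT .
\]
Let $K$ be the set of models of value at most $\Gamma$. It contains $v^*$, and it is described by a linear program of polynomial size.

\subsection{Step 3: Sharing the Demands}
The next lemma concerns the demand of one location. Think of $A$ as the clusters that open a candidate, and of $B\subseteq A$ as those whose candidate claims this demand.

\begin{lemma}\label{lem:share}
Let $p_1,\dots,p_m\ge0$ have sum $Q\le1$. Let $A\subseteq[m]$ contain each index independently with probability $q$, and let $B$ contain each $i\in A$ independently with probability $p_i$. In time $2^{O(m)}$ times a polynomial we can compute numbers $w_i\in[0,\lambda(1-q)]$, shares $s_i(A)$, and a randomized rule that, given $(A,B)$, selects at most one \emph{winner} in $B$, such that
\begin{itemize}
\item[(1)] $\sum_is_i(A)=Q$ and $\Pr[i\text{ wins}\mid A]\le s_i(A)\le\beta p_i$ for all $A$ and $i$;
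\item[(2)] $\E[s_i(A)\mathbf 1_{i\notin A}]=(1-q+w_i)p_i$ and $\E[s_i(A)\mathbf 1_{i\in A}]=(q-w_i)p_i$;
\item[(3)] $\Pr[i\text{ wins}]\ge y(w_i)\,p_i$.
\end{itemize}
\end{lemma}
The proof is in Appendix~\ref{app:share}. For $\beta=1$ the lemma follows from the fair contention resolution scheme of Feige and Vondr\'ak~\cite{FV}.

Let $v=(p,g)\in K$. For each $j$, apply Lemma~\ref{lem:share} to the numbers $p_{ij}$ of the contested pairs $(i,j)$. Fix $A\subseteq I$, and let $A_j$ be the set of $i\in A$ for which $(i,j)$ is contested. Let $s_{ij}$ be the share $s_i(A_j)$ if $(i,j)$ is contested, and let $s_{ij}=p_{ij}$ otherwise.

We also use the same rule with other claim probabilities $S_{ij}\in[0,1]$, $i\in A_j$. Let $\kappa_{ij}(S)$ be the probability that $i$ wins, when $B$ contains $i$ and contains each other $i'\in A_j$ independently with probability $S_{i'j}$. This is a multilinear function that does not depend on $S_{ij}$, and $\sum_iS_{ij}\kappa_{ij}(S)\le1$. For $i\notin A_j$, every term containing $\kappa_{ij}$ is read as $0$.

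Let $(\omega_{ij})_{i\in[k]}$ be the probability vector proportional to the nonnegative numbers $s_{ij}-p_{ij}\kappa_{ij}(p)$, or any probability vector if they all vanish. Define
\[
X_{ij}(S)=S_{ij}\kappa_{ij}(S)+\Bigl(1-\sum_{i'}S_{i'j}\kappa_{i'j}(S)\Bigr)\omega_{ij}.
\]
So the winner serves $j$, and if there is no winner the demand is split according to $\omega$. Finally, let $c^A_{ij}=b_{ij}$ for $i\in A$, and $c^A_{ij}=a_{ij}$ for $i\notin A$.

\begin{lemma}\label{lem:A}
There is a set $A\subseteq I$, which we find by enumeration, with the following properties.

\textup{[\textbf{3a}]}. For every $S$ and $j$, $(X_{ij}(S))_{i\in[k]}$ is a probability vector. Moreover, $X_{ij}(p)=s_{ij}$.

\textup{[\textbf{3b}]}. $\sum_jd_js_{ij}\le\beta M$ for all $i$.

\textup{[\textbf{3c}]}. $\displaystyle\sum_{i,j}d_j\bigl(s_{ij}c^A_{ij}-R_jg_{ij}\kappa_{ij}(p)\bigr)+2\sum_{(i,j)\ \mathrm{remote}}d_jp_{ij}\,c(j,Z)\le\Gamma$.
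\end{lemma}
\begin{proof}
Properties \textbf{3a} and \textbf{3b} hold for every $A$ by Lemma~\ref{lem:share}(1). For \textbf{3c}, put each $i\in I$ in $A$ independently with probability $q$. A pair that is not contested contributes exactly $d_j\Phi_{ij}$ in expectation. For a contested pair with $p_{ij}>0$, Lemma~\ref{lem:share}(3) gives $\E[\kappa_{ij}(p)]\ge y(w_i)$. If $p_{ij}=0$, then $g_{ij}=0$. Together with Lemma~\ref{lem:share}(2), this shows that a contested pair contributes at most $d_j\Phi_{ij}$ in expectation. So the expected left-hand side is at most $\Phi(v)\le\Gamma$.
\end{proof}

\subsection{Step 4: Rounding or Improving the Model}
We keep a \emph{state} $(S,G)$ with entries $S_{ij},G_{ij}\in[0,1]$ for $i\in A_j$. Initially $(S,G)=(p,g)$ on these entries. Let $D_{iz}=\max\{c(z,u):u\in F_i\cup\{\ell_i\}\}$. The \emph{tests} are the following $k|Z|+1$ functions of the state:
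\begin{align*}
\Psi_0&=\sum_{(i,j)\text{ near}}d_j\bigl(X_{ij}(S)c^A_{ij}-R_jG_{ij}\kappa_{ij}(S)\bigr)+\sum_{(i,j)\text{ remote}}d_jX_{ij}(S)\,c(j,Z),\\
\Psi_{iz}&=D_{iz}\sum_{j:\ z(j)=z,\ (i,j)\text{ near}}d_jX_{ij}(S),\qquad i\in[k],\ z\in Z .
\end{align*}
Each test is an affine function of the entries $(S_{ij},G_{ij})_j$ of one cluster $i$ when all other entries are fixed. Put
\[
\eta=\frac{\eps}{k(k|Z|+1)},\qquad H=\frac{224k^2}{\eps},\qquad\nu=\frac{\eta^2}{6H^2}.
\]

\begin{proc}[Round]\label{proc:round}
Set $f_i:=\ell_i$ for $i\notin A$. For each $i\in A$ in turn:
\begin{enumerate}
\item For each $u\in F_i$, solve a linear program to look for new values $S_{ij}\in[0,1]$ which, together with the new values $G_{ij}=S_{ij}(b_{ij}-c(j,u))/R_j$, change every test by at most $\eta\Gamma$.
\item If no $u$ admits such values, stop and report failure at $i$.
\item Otherwise set $f_i:=u$ for one such $u$. Round the new $S_{ij}$ down to multiples of $\nu$, recompute $G_{ij}$ by the same formula, and update the state.
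\end{enumerate}
\end{proc}

We compare models with the semidefinite inner product
\[
\langle(p,g),(p',g')\rangle=\sum_{(i,j)\text{ contested}}d_jR_j\,(p_{ij}p'_{ij}+g_{ij}g'_{ij})
\]
and its seminorm $\|\cdot\|$. By property \textbf{1a}, $\sum_jd_jR_j\le7\Gamma/\eps$. So a vector whose entries are at most $t$ in absolute value has seminorm at most $t\sqrt{H\Gamma}$.

If $(i,j)$ is near, then $D_{i\,z(j)}\le c(j,Z)+R_j\le2R_j$. Hence each test has the form $\sum_jd_jR_j\psi_j$, where $\psi_j$ depends only on the entries of $j$, and $|\psi_j|\le k+1$ in every state. Therefore a change $\Delta$ in the entries of one cluster changes the test by $\langle\xi,\Delta\rangle$, where the \emph{gradient} $\xi$ is supported on that cluster and has entries at most $4k$ in absolute value. In particular,
\begin{equation}\label{eq:grad}
\|\xi\|^2\le2\cdot16k^2\cdot7\Gamma/\eps=H\Gamma .
\end{equation}

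\begin{lemma}\label{lem:success}
If Procedure~\ref{proc:round} does not fail, then $f_1,\dots,f_k$ are distinct and can serve all demand, with loads at most $\beta M$, at cost at most $(1+2\eps)\Gamma$.
\end{lemma}
\begin{proof}
The centers are distinct by property \textbf{1b}. By \eqref{eq:grad}, the rounding in line 3 changes a test by at most $\nu H\Gamma\le\eta\Gamma$. So the whole procedure changes each test by at most $2k\eta\Gamma$, and the absolute changes of all tests sum to at most $2\eps\Gamma$.

Let $(S,G)$ be the final state. We build a flow in three parts.
\begin{itemize}
\item[(i)] For each pair $(i,j)$, location $j$ sends $d_jX_{ij}(S)$ to $f_i$ if the pair is near, and to $z(j)$ if it is remote.
\item[(ii)] For each remote pair $(i,j)$, landmark $z(j)$ sends $d_js_{ij}=d_jp_{ij}$ to $f_i$.
\item[(iii)] For each $i$ and $z$, center $f_i$ sends $\sum_{j:\,z(j)=z,\ (i,j)\text{ near}}d_j(X_{ij}(S)-s_{ij})$ to $z$. A negative amount is sent in the opposite direction.
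\end{itemize}
Since $\sum_i(X_{ij}(S)-s_{ij})=0$ for every $j$, each landmark passes on exactly what it receives. Each location $j$ supplies $d_j$, and center $f_i$ absorbs $\sum_jd_js_{ij}\le\beta M$. Decomposing the flow into paths and using the triangle inequality gives an assignment with these loads and no larger cost.

For $i\in A_j$ we have $X_{ij}(S)\ge S_{ij}\kappa_{ij}(S)$ and $b_{ij}\ge c(j,f_i)$, so
\[
X_{ij}(S)\,c(j,f_i)\le X_{ij}(S)\,b_{ij}-R_jG_{ij}\kappa_{ij}(S).
\]
Thus part (i) costs at most the final value of $\Psi_0$. Part (ii) costs at most $\sum_{\text{remote}}d_jp_{ij}(c(j,Z)+c^A_{ij})$. By property \textbf{3a}, this sum plus the initial value of $\Psi_0$ is the left-hand side of \textbf{3c}. Part (iii) costs at most the sum of the absolute changes of the tests $\Psi_{iz}$. The total is at most $\Gamma+2\eps\Gamma$.
\end{proof}

\begin{proc}[Improve]\label{proc:improve}
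Suppose that Procedure~\ref{proc:round} fails at $i$. For each test, let $\xi$ be its gradient with respect to cluster $i$ in the current state. For each sign, round the entries of $v\pm(\eta/H)\xi$ to multiples of $\nu$, and output a model in $K$ that is closest to the result in the seminorm.
\end{proc}

\begin{lemma}\label{lem:fail}
One of the $2(k|Z|+1)$ models $v'$ produced by Procedure~\ref{proc:improve} satisfies
\[
\|v'-v^*\|^2\le\|v-v^*\|^2-\frac{\eta^2\Gamma}{2H}.
\]
\end{lemma}
\begin{proof}
At the time of failure, the entries of cluster $i$ are still those of $v$. The choice $u=o_i$, $S_{ij}=x^*_{ij}$ would replace them by the entries of $v^*$. As this choice was rejected, $\langle\pm\xi,v^*-v\rangle>\eta\Gamma$ for some test and sign. By \eqref{eq:grad},
\[
\bigl\|v\pm\tfrac\eta H\xi-v^*\bigr\|^2\le\|v-v^*\|^2-\frac{2\eta^2\Gamma}{H}+\frac{\eta^2\Gamma}{H}.
\]
We have $\|v-v^*\|^2\le H\Gamma$, so rounding adds at most $(2\nu+\nu^2)H\Gamma\le\eta^2\Gamma/(2H)$ to the squared distance. Projection onto the convex set $K$ does not increase the distance to $v^*\in K$.
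\end{proof}

\section{Analysis}
After Steps 1 and 2, we start from any model in $K$ and run Step 3 and Procedure~\ref{proc:round}. On failure, we recurse on every model produced by Procedure~\ref{proc:improve}, up to depth $\lceil2H^2/\eta^2\rceil$. The initial squared distance to $v^*$ is at most $H\Gamma$, so by Lemma~\ref{lem:fail} some branch succeeds. By Lemma~\ref{lem:success}, its centers admit an assignment with violation $\beta$ and cost at most
\[
(1+2\eps)\Gamma\le(1+\beta q+O(\eps))\,\OPT\le(\tau(\beta)+O(\eps))\,\OPT .
\]
We solve a transportation problem for each set of centers found, and keep the cheapest solution.

The recursion has $2^{\poly(k/\eps)}$ nodes. Each node takes $2^{O(k)}$ times polynomial time, since it only applies Lemma~\ref{lem:share}, enumerates $A$, and solves linear and convex quadratic programs. The rounding to multiples of $\nu$ prevents the encoding lengths from growing along the way. By Lemma~\ref{lem:guess}, it is enough to repeat the whole algorithm $2^{\poly(k/\eps)}$ times. Rescaling $\eps$ gives our main result.

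\begin{theorem}\label{thm:main}
For every rational $\beta\in[1,1.03]$ and every $\eps>0$, there is a randomized algorithm for the hard uniform capacitated $k$-median problem that, with probability at least $1/2$, finds a solution with violation $\beta$ and cost at most
\[
\Bigl(1+\beta\ln\frac2\beta+\eps\Bigr)\OPT .
\]
Its running time is $2^{\poly(k/\eps)}$ times a polynomial in the input length. In particular, ratio $1+\ln2+\eps$ is achieved without violating any constraint.
\end{theorem}

Theorem~\ref{thm:lower} in Appendix~\ref{app:lower} shows that under Gap-ETH this ratio is optimal for every such $\beta$.

\newpage
{\large\bf APPENDIX}
\appendix

\section{Matching Lower Bounds}\label{app:lower}
We reduce from the following task. We are given a family $\mathcal S$ of subsets of a universe $U$, with the promise that some $k$ of them cover $U$. For a constant $\delta>0$, we must find $k$ sets that cover a $1-1/e+\delta$ fraction of $U$. For every $\delta>0$ this task is NP-hard~\cite{Feige}. Under randomized Gap-ETH it cannot be done in time $T(k)\,n^{o(k)}$ for any function $T$, where $n$ is the input length~\cite[Corollary 2]{Man}.

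Call a collection of $a\le k$ sets \emph{$\delta$-good} if it leaves at most an $e^{-a/k}-\delta$ fraction of $U$ uncovered. By the promise, each greedy step covers at least a $1/k$ fraction of what remains. So $k-a$ greedy steps extend a $\delta$-good collection to $k$ sets that miss at most a $1/e-\delta/e$ fraction. Finding a $\delta$-good collection is therefore hard in both senses, for every constant $\delta>0$.

As in~\cite{GK}, we use the metric on $N=U\cup\mathcal S$ in which an element and a set are at distance $1$ if the set contains the element, and at distance $3$ otherwise. All other pairs of distinct locations are at distance $2$.

\begin{theorem}\label{thm:lower}
Let $\beta\in[1,2]$ and $\gamma>0$. Under randomized Gap-ETH, no algorithm with running time $T(k)\,n^{o(k)}$ finds a solution of CKM with violation $\beta$ and cost at most $(\tau(\beta)-\gamma)\OPT$, even if all demands are $1$. The same task is NP-hard.
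\end{theorem}
\begin{proof}
We may assume $\gamma\le1$. Let $\eps=\gamma/60$. We may also assume $|\mathcal S|\ge k\ge4/\eps^2$, since otherwise a cover can be found in polynomial time. By duplicating all elements equally often, we arrange that $M=|U|/k$ is an integer and $|\mathcal S|+k\le\eps|U|$.

Fix a cover by $k$ distinct sets, and assign each element to one of these sets that contains it. Let $n_1,\dots,n_k$ be the loads, and let $E=\sum_i\max\{n_i-M,0\}$. The reduction tries both of the following methods.

\textbf{(a) $E>\eps|U|$.} Let $m$ be the number of loads above $M$. The corresponding sets cover at least $W=mM+E\le|U|$ elements. So the first $a=\lceil\eps m\rceil$ greedy sets cover at least
\[
W(1-e^{-\eps})\ge\eps W-\eps^2|U|/2\ge(a-1)M+\eps^2|U|/2
\]
elements. The uncovered fraction is at most $1-a/k+1/k-\eps^2/2\le e^{-a/k}-\eps^2/4$. Thus a prefix of the greedy sequence is $(\eps^2/4)$-good.

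\textbf{(b) $E\le\eps|U|$.} Consider the CKM instance on $N$ with unit demands, capacity $M$, and $k'=k+\lceil2\eps k\rceil\le(1+3\eps)k$ centers. The cover serves all but $E$ elements at distance $1$. The remaining demand is $E+|\mathcal S|\le2\eps|U|$, and the extra centers can serve it at distance at most $3$. So $\OPT\le(1+6\eps)|U|$. As $\tau(\beta)\le2$, the algorithm returns a solution of cost at most $(\tau(\beta)-\gamma+12\eps)|U|$.

Suppose that this solution opens $a$ sets, and that they miss a fraction $u$ of $U$. An element that is not a center pays at least $1$. If it is missed, it pays $3$ per unit sent to a set and $2$ per unit sent to an element. The centers at elements receive at most $\beta M(k'-a)$ units in total. Hence the cost is at least
\[
(1+2u)|U|-\beta M(k'-a)-3k'\ge\bigl(1+2u-\beta(1-a/k)-12\eps\bigr)|U|.
\]
For all $t$ we have $\tau(\beta)\le1+2e^{-t}-\beta(1-t)$. Taking $t=a/k$ and comparing the two bounds gives $u\le e^{-a/k}-\gamma/2+12\eps$.

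If $a>k$, we repeatedly delete the set that covers the fewest elements on its own, until $k$ sets remain. Each deletion uncovers at most $|U|/k$ elements, so $u$ grows by at most $3\eps$. In either case we obtain a $(\gamma/4)$-good collection.
\end{proof}

When many centers are available, hard capacities can be used to block locations. This gives a larger lower bound for polynomial time.

\begin{theorem}\label{thm:poly}
For every $\gamma>0$, it is NP-hard to approximate CKM within $1+2/e-\gamma$ without violation, even if the demands are polynomially bounded integers.
\end{theorem}
\begin{proof}
Let $M=3|U|$. Give each element demand $M+1$ and each set demand $0$, and allow $k+|U|$ centers. Opening all elements and a cover costs $|U|$.

Consider a solution of cost at most $(1+2/e-\gamma)|U|$. It opens every element, because a closed element costs more than $3|U|$. So it opens at most $k$ sets, and by feasibility at least one. Let $\pi(j)$ be the distance from location $j$ to the nearest open set. Then $c(i,j)\ge\pi(j)-\pi(i)$, and $\pi$ vanishes on the open sets. The cost is therefore at least
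\[
\sum_{j\in U}(M+1)\pi(j)-\sum_{i\in U}M\pi(i)=(1+2u)|U|,
\]
where $u$ is the fraction of $U$ missed by the open sets. Hence $u\le1/e-\gamma/2$.
\end{proof}

\section{Proof of Lemma \ref{lem:guess}}\label{app:guess}
\begin{proof}
Property \textbf{1a} always holds, because $Z\supseteq Z_0$ and the uncapacitated optimum is at most $\OPT$. We first show that the landmarks are useful with probability at least $1/2$. Then we describe choices in lines 4 and 5 that give the other properties.

\textbf{The landmarks.} Let $t_i$ be the least $t$ such that $o_i$ serves at least $\eps L_i$ demand from locations outside $Z$ within distance $t$ of $o_i$. Put $t_i=\infty$ if there is no such $t$. This number never decreases as $Z$ grows. Call a round \emph{good} for $i$ if $t_i=\infty$ at its start, or if it adds a location within distance $t_i+2\eps\rho_i$ of $o_i$.

Suppose that $t_i<\infty$ at the start of a round, and let $Y$ be the set of locations outside $Z$ within distance $t_i$ of $o_i$. If some $j\in Y$ is within $\eps\rho_i$ of some $z\in Z_0$, then the location added for $z$ is within $2\eps\rho_i$ of $j$, and the round is good. Otherwise the sampled location lies in $Y$ with probability at least
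\[
\frac{\eps L_i\cdot\eps\rho_i}{7\,\OPT}\ge\frac{\eps^2}{7k}.
\]
So the expected number of rounds until $2k$ of them are good is at most $14k^2/\eps^2$. By Markov's inequality and a union bound, with probability at least $1/2$ every $i$ has $2k$ good rounds. Assume this. Let $t_i$ now refer to the final $Z$, and put $r_i=t_i+2\eps\rho_i$. Whenever $t_i<\infty$, at least $2k$ landmarks lie within distance $r_i$ of $o_i$.

\textbf{The set $I$.} Let $h_i=c(o_i,Z)$. Call $j$ \emph{loose} for $i$ if $c(j,Z)\ge\eps\rho_i$, and let $\phi_iL_i$ be the demand that $o_i$ serves from loose locations. Put $e_{ij}=h_i$ for loose $j$, and $e_{ij}=0$ otherwise. We want
\[
I=\bigl\{i:\ 2\phi_ih_i>q\,(C_i/L_i+9\eps\rho_i)\bigr\}.
\]
Fix $i$ and drop the index. Let $\phi'L$ be the demand that $o$ serves from outside $Z$, so that $\phi'\ge\phi$.

If $\phi'\le1/6$, then $C\ge\frac56hL$. Hence $h\le8\rho$ and $2\phi h\le0.4\,C/L$, so $i\notin I$.

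If $\phi'>1/6$, then $t<\infty$ and $C/L\ge(1-\phi')h+(\phi'-\eps)t$. Thus $t\le7\rho$ and $h\le r\le8\rho$, and
\[
\mu:=(1-\phi)h+\phi r\le(1-\phi')h+\phi'r\le C/L+9\eps\rho .
\]
Let $s=\sqrt{\phi h/r}\in[0,1]$. As $h+\phi r\ge2sr$, we have $\mu\ge r(2s-s^2)$. Suppose now that $i\in I$. Then $2s^2r>q\mu$, which gives $s>2q/(2+q)>0.49$. In particular $\phi\ge s^2>1/5$. Since $(1-q)/(3q-1)<0.35$, we also have
\[
q(2s-s^2)-(1-q)-(2q-1)s^2=(1-s)\bigl((3q-1)s-(1-q)\bigr)\ge0 .
\]
Therefore $(1-q)r+(2q-1)\phi h\le q\mu$. Multiplying by $L$ gives the last inequality of \textbf{1d}.

For every $i$ and $j$, define a landmark $z_{ij}$ as $z(o_i)$ if $j$ is loose for $i$, and as $z(j)$ otherwise. By the triangle inequality,
\begin{equation}\label{eq:via}
c(j,z_{ij})+c(z_{ij},o_i)\le c(j,o_i)+2e_{ij}+2\eps\rho_i .
\end{equation}

\textbf{The leaders outside $I$.} Start with the centers $o_1,\dots,o_k$, and treat the indices $i\notin I$ one at a time. Let $(z(o_i),\theta)$ be the type of $o_i$, and consider the affine function
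\[
U(t)=\sum_jd_jx^*_{ij}\bigl(c(j,z_{ij})+c(z(o_i),z_{ij})+\eps\,\theta_{z_{ij}}t\bigr).
\]
Any location $u$ of the same type serves cluster $i$ at cost at most $U(c(u,Z))$. By \eqref{eq:via} and $h_i\le8\rho_i$,
\[
U(h_i)\le C_i+2\phi_ih_iL_i+10\eps L_i\rho_i\le(1+q)C_i+O(\eps)L_i\rho_i .
\]
Take the first $k$ locations of this type if $U$ is nondecreasing, and the last $k$ otherwise. If $o_i$ is among them, let $\ell_i=o_i$. If not, let $\ell_i$ be one of them that differs from the other $k-1$ current centers, and replace the center $o_i$ by $\ell_i$. In both cases $\ell_i\in P$ and $U(c(\ell_i,Z))\le U(h_i)$. This gives \textbf{1c}, and the $k$ current centers stay distinct.

\textbf{The leaders and candidates in $I$.} For each $i\in I$ in turn, let $\ell_i$ be a landmark within distance $r_i$ of $o_i$ that differs from the $k$ current centers and from the leaders already chosen in $I$. At most $2k-1$ locations are excluded, so such a landmark exists. This gives the first inequality of \textbf{1d}.

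At most $L_i/10$ of the demand of cluster $i$ is farther than $10\rho_i$ from $o_i$. Since $\phi_i>1/5$ and $h_i\le8\rho_i$, at least $L_i/10$ demand lies on locations $j$ with $\eps\rho_i\le c(j,Z)\le18\rho_i$. Line 5 samples such a location with probability at least $\eps/(70k)$. One of the allowed values of $m$ then gives $\eps\rho_i/2<\sigma\le\eps\rho_i$. Take $z_i=z(o_i)$ and
\[
n_z=\bigl\lceil(c(o_i,z)-c(z_i,z))/\sigma\bigr\rceil ,
\]
so that $|n_z|\le h_i/\sigma+1\le16/\eps+1$. If $o_i$ receives color $i$ for each $i\in I$, then \textbf{1b} holds. Moreover, every $u\in F_i$ satisfies $c(u,z)\le c(o_i,z)+\eps\rho_i$ for all $z\in Z$. Going from $j$ to $u$ through $z(j)$ gives $c(j,u)\le c(j,o_i)+2c(j,Z)+\eps\rho_i$. Going through $z_{ij}$ and using \eqref{eq:via} gives $c(j,u)\le c(j,o_i)+2e_{ij}+3\eps\rho_i$. This completes \textbf{1d}.

There are at most $|Z|(2/\eps+1)^{|Z|}$ types, so $|P|\le2^{\poly(k/\eps)}$. Hence Procedure~\ref{proc:guess} makes all the choices above with probability at least $2^{-\poly(k/\eps)}$.
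\end{proof}

\section{Proof of Lemma \ref{lem:share}}\label{app:share}
\begin{proof}
For $X\subseteq[m]$ write $p(X)=\sum_{i\in X}p_i$ and $\cov(X)=1-\prod_{i\in X}(1-p_i)$. Let $\sigma=\sum_ip_i^2$ and $\delta=2\lambda/q\le0.091$.

\textbf{The shares.} Let $\chi(t)=\lambda(2q-t)/q^2$. For $t\in[0,1]$ we have $0\le\chi(t)\le\delta$ and $t\chi(t)\le\lambda$. Start with the shares $p_i$. For each $i\in A$ and $i'\notin A$, transfer the amount $p_ip_{i'}\,\chi(p(A)+p_{i'})$ from $i$ to $i'$. Let $s_i(A)$ be the result.

The total is still $Q$. An index $i\notin A$ receives $p_i\,p(A)\chi(p(A)+p_i)\le\lambda p_i$, and an index $i\in A$ gives away at most $\delta p_i$. So
\begin{equation}\label{eq:shares}
(1-\delta)p_i\le s_i(A)\le\beta p_i .
\end{equation}
Because $\chi$ is affine, the expected transfer from $i$ to $i'$ is $q(1-q)p_ip_{i'}\chi(m_{ii'})$, where
\[
m_{ii'}=p_i+p_{i'}+q(Q-p_i-p_{i'})\le q+(1-q)(p_i+p_{i'}).
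\]
This is symmetric in $i$ and $i'$. Hence (2) holds with
\[
w_i=q(1-q)\sum_{i'\ne i}p_{i'}\chi(m_{ii'})=\E\bigl[\mathbf 1_{i\notin A}\,p(A)\chi(p(A)+p_i)\bigr]\in[0,\lambda(1-q)].
\]
The bound on $m_{ii'}$ gives $w_i\ge\lambda(1-q)\bigl(Q-p_i-\frac{1-q}{q}(p_i+\sigma)\bigr)$. Using $1-q\le0.34$, $(1-q)/q\le0.52$ and $e^{-q}\le\beta/2$, we get
\begin{equation}\label{eq:y}
y(w_i)\le1-e^{-q}+0.17\lambda\,(1-Q+1.52\,p_i+0.52\,\sigma).
\end{equation}

\textbf{The rule.} Build a flow network with the following arcs:
\begin{itemize}
\item from the source to each pair $(A,B)$ with $B\subseteq A$, of capacity $\Pr[A,B]$;
\item from $(A,B)$ to $(A,i)$ for each $i\in B$, of infinite capacity;
\item from $(A,i)$ to $i$ for each $i\in A$, of capacity $\Pr[A](1-\delta)p_i$;
\item from $i$ to the sink, of capacity $y(w_i)p_i$.
\end{itemize}
Suppose that some flow saturates all arcs into the sink. Given $(A,B)$, let $i\in B$ win with probability equal to the flow from $(A,B)$ to $(A,i)$ divided by $\Pr[A,B]$. If $\Pr[A,B]=0$, nobody wins. Then (3) holds, and (1) follows from \eqref{eq:shares}.

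Consider a finite cut. Let $T\subseteq[m]$ be the indices on its sink side, and let $W_A$ be the set of $i\in T\cap A$ for which $(A,i)$ is on the source side. Every $(A,B)$ such that $B$ meets $(T\cap A)\setminus W_A$ lies on the sink side. By the max-flow min-cut theorem, it is enough to prove
\begin{equation}\label{eq:cut}
\sum_{i\in T}y(w_i)p_i\le\E\bigl[(1-\delta)p(W_A)+\cov((T\cap A)\setminus W_A)\bigr].
\end{equation}
Put $t=p(T)$, $\sigma_T=\sum_{i\in T}p_i^2$ and $\Delta=t(1-t)+\sigma_T$.

\textbf{The left-hand side of \eqref{eq:cut}.} We have $t\sigma\le\sigma_T+t(Q-t)$. So \eqref{eq:y} gives
\begin{equation}\label{eq:left}
\sum_{i\in T}y(w_i)p_i\le t(1-e^{-q})+0.17\lambda\bigl(t(1-t)+2.04\,\sigma_T\bigr)\le t(1-e^{-q})+0.011\,\Delta .
\end{equation}

\textbf{The right-hand side of \eqref{eq:cut}.} Fix $A$, and let $X=T\cap A$ and $Y_i=p(X\setminus\{i\})$. The difference $\cov(X)-\cov(X\setminus W_A)$ is the probability that $B\cap X$ is a nonempty subset of $W_A$. This is at most the probability that a uniformly chosen member of $B\cap X$ exists and lies in $W_A$. An index $i\in X$ is the chosen member with probability at most
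\[
p_i\bigl(1-\tfrac12\cov(X\setminus\{i\})\bigr)\le p_i\bigl(1-\tfrac12(1-e^{-Y_i})\bigr)\le p_i(1-0.3\,Y_i).
\]
Since $2\delta/q\le0.3$, we have $\delta-0.3\,Y_i\le\delta(1-Y_i/q)^2$. Hence
\[
(1-\delta)p(W_A)+\cov(X\setminus W_A)\ge\cov(X)-\delta\sum_{i\in X}p_i(1-Y_i/q)^2 .
\]
Now let $A$ be random. For $i\in T$, the variable $Y_i$ is independent of the event $i\in A$. Its mean is $q(t-p_i)$ and its variance is at most $q(1-q)\sigma_T$. Therefore
\[
\E\sum_{i\in X}p_i(1-Y_i/q)^2\le q\sum_{i\in T}p_i\Bigl(1-t+p_i+\frac{1-q}{q}\sigma_T\Bigr)\le\Delta .
\]
So the right-hand side of \eqref{eq:cut} is at least $1-\prod_{i\in T}(1-qp_i)-\delta\Delta$.

It remains to estimate the product. Let $\alpha=q^2\sigma_T/2\le1/4$. By the Cauchy--Schwarz inequality, $\sum_{i\in T}(qp_i)^3\ge4\alpha^2$. We also have $\ln(1-z)\le-z-z^2/2-z^3/3$ for $z\in[0,1)$, and $\ln(1-\alpha)\ge-\alpha-\alpha^2$. Thus
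\[
\prod_{i\in T}(1-qp_i)\le e^{-qt-\alpha-\alpha^2}\le e^{-qt}(1-\alpha).
\]
Let $\zeta=q^2e^{-q}/2$, so that $\zeta\ge0.11$ and $e^{-qt}\alpha\ge\zeta\sigma_T$. On $[0,1]$ the second derivative of $1-e^{-qt}$ is at most $-2\zeta$, so $1-e^{-qt}\ge t(1-e^{-q})+\zeta\,t(1-t)$. The right-hand side of \eqref{eq:cut} is therefore at least
\[
t(1-e^{-q})+(\zeta-\delta)\Delta\ge t(1-e^{-q})+0.019\,\Delta .
\]
Together with \eqref{eq:left}, this proves \eqref{eq:cut}. The network has $2^{O(m)}$ nodes, which gives the running time.
\end{proof}

\end{document}
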